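\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigprop}[bigthm]{Proposition}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\tX}{\widetilde X}
\newcommand{\Xo}{X^\circ}
\newcommand{\Go}{G^\circ}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\su}{\mathfrak{su}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hom}{Hom}
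\DeclareMathOperator{\supp}{supp}

\title[Klt pairs with trivial log canonical class]{Klt pairs with trivial log canonical class.\\ Holonomy, orbifold tensors, and complex reflections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the holonomy of the singular Ricci-flat metrics on compact K\"ahler klt pairs $(X,\Delta)$ with $K_X+\Delta\equiv0$ and arbitrary real coefficients. We prove a Bochner principle for orbifold tensors and show that a finite cover splits according to holonomy. Apart from a torus and irreducible Calabi--Yau and symplectic varieties, the factors are rationally connected. The holonomy group of such a factor is either dense in a group containing $\SU(n)$, or one of nine exceptional complex reflection groups in dimension two, three or four. The theorem of Greb--Guenancia--Kebekus that the holonomy group has finitely many components fails for pairs, even with rational coefficients. We determine exactly when it holds.
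\end{abstract}

\maketitle

\section{Introduction}

A \emph{Calabi--Yau pair} is a klt pair $(X,\Delta)$ with $c_1(K_X+\Delta)=0\in H^2(X,\R)$. Here $X$ is a normal, connected, compact K\"ahler space and $\Delta=\sum d_iD_i$ is an $\R$-divisor with $0<d_i<1$. The known structure theorem for these pairs reads as follows.

\begin{thm}[{Decomposition Theorem for pairs, \cite{MW}, \cite[Cor.~1.4]{MWWZ}}]\label{thm:MW}
Every Calabi--Yau pair has a finite quasi-\'etale cover of the form
$$(R,\Delta_R)\times T\times\prod\nolimits_iY_i\times\prod\nolimits_jZ_j,$$
where $R$ is rationally connected, $T$ is a complex torus, the $Y_i$ are irreducible Calabi--Yau varieties and the $Z_j$ are irreducible holomorphic symplectic varieties. \qed
\end{thm}

For $\Delta=0$, this is the singular Beauville--Bogomolov theorem \cite{Dru18,GGK19,HP19,BGL22}, and the factors are explained by holonomy. The explanation rests on the two main theorems of Greb, Guenancia and Kebekus \cite[Thms.~A and B]{GGK19}. On a projective klt variety with $K_X\equiv0$, holomorphic tensors are parallel for the singular Ricci-flat metric, and the holonomy group becomes connected on a finite quasi-\'etale cover. Both were extended to K\"ahler spaces in \cite{CGGN22}.

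If $\Delta\ne0$, Theorem~\ref{thm:MW} places the whole boundary in one factor, and says nothing more about that factor. Yet every K\"ahler class $\alpha$ contains a unique singular Ricci-flat metric $\omega_\alpha$. It is smooth on
$$\Xo:=X_{\mathrm{reg}}\setminus\supp\Delta$$
and has cone angle $2\pi(1-d_i)$ along $D_i$. We write $G$ for the holonomy group of $(\Xo,\omega_\alpha)$ and $\Go$ for the restricted holonomy group.

This paper extends the two theorems of \cite{GGK19} to all Calabi--Yau pairs. For effective boundaries this is the whole range in which the metrics exist, because the klt condition says that their volume form has finite mass.

\subsection{The Bochner principle}

Let $W$ be a unitary local system on $\Xo$. A holomorphic section of $(T\Xo)^{\otimes p}\otimes(T^*\Xo)^{\otimes q}\otimes W$ is an \emph{orbifold tensor} if it is locally bounded for the model metric
\begin{equation}\label{eq:model}
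|z|^{-2d_i}\,\sqrt{-1}\,dz\wedge d\bar z+\sum\nolimits_k\sqrt{-1}\,dy_k\wedge d\bar y_k
\end{equation}
near every point where $X$ and $\supp\Delta=\{z=0\}$ are smooth. This condition is independent of $\alpha$. It imposes nothing in codimension two, and it is empty if $\Delta=0$.

\begin{bigthm}[Bochner principle]\label{thm:A}
Let $(X,\Delta)$ be a Calabi--Yau pair, $\alpha$ a K\"ahler class and $W$ a unitary local system on $\Xo$. A holomorphic tensor on $\Xo$ with values in $W$ is parallel for $\omega_\alpha$ if and only if it is an orbifold tensor.
\end{bigthm}

\subsection{The holonomy cover}

A coefficient is \emph{standard} if it equals $1-1/m$ for an integer $m$. A finite cover $Y\to X$, with $Y$ normal and connected, is \emph{orbi-\'etale} if it is branched in codimension one only over components with standard coefficient $1-1/m$, with ramification indices dividing $m$. Such a cover is a Calabi--Yau pair in a natural way. For $\Delta=0$, these are the quasi-\'etale covers.

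Let $\Gamma\subset\U(1)$ be the group generated by the numbers $e^{2\pi\sqrt{-1}d_i}$, and set
$$\U_\Gamma(n):=\{g\in\U(n)\mid\det g\in\Gamma\}.$$

\begin{bigthm}[Holonomy cover]\label{thm:B}
Every Calabi--Yau pair $(X,\Delta)$ has an orbi-\'etale cover that is a product of Calabi--Yau pairs with the following properties. For every K\"ahler class $\alpha$ on $X$, the pull-back of $\omega_\alpha$ is a product of singular Ricci-flat metrics on the factors. Each factor is of one of the following types, independently of $\alpha$. Here the dimension $n$ and the groups $G$ and $\Gamma$ refer to the factor.
\begin{enumerate}
\item A torus without boundary, with $G=\{1\}$.
\item An irreducible Calabi--Yau variety without boundary, with $G=\SU(n)$ and $n\ge3$.
\item An irreducible holomorphic symplectic variety without boundary, with $G=\Sp(n/2)$.
\item A rationally connected pair with $G=\U_\Gamma(n)$ and $n\ge1$.
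\item A rationally connected pair with flat metric and $n\ge2$, where $G$ is a finitely generated dense subgroup of $\U_\Gamma(n)$.
\item A rationally connected pair with flat metric, where $G$ is one of the Shephard--Todd groups
$$G_4,\ G_5,\ G_8,\ G_{10},\ G_{16},\ G_{18},\ G_{20}\ \ (n=2),\qquad G_{25}\ \ (n=3),\qquad G_{32}\ \ (n=4).$$
\end{enumerate}
A factor of type (4), (5) or (6) has a non-standard coefficient, and its holonomy remains irreducible on every orbi-\'etale cover.
\end{bigthm}

\subsection{Irreducible pieces of the decomposition}

All three new types occur.

\begin{bigprop}[Realisation]\label{prop:C}
In every dimension $n\ge2$, types (4) and (5) occur on $\PP^n$ with rational coefficients. Each of the groups in (6) occurs, with the possible exception of $G_{20}$.
\end{bigprop}

We have not been able to decide whether $G_{20}$ occurs. It has the same projective image as $G_{16}$, so the classification is exact modulo scalars. The closures in $\PU(n)$ of the holonomy groups of the non-torus factors are precisely the following groups:
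\begin{itemize}
\item $\PU(n)$ and, for even $n$, the image of $\Sp(n/2)$;
\item $\mathfrak A_4$, $\mathfrak S_4$ and $\mathfrak A_5$, for $n=2$;
\item the Hessian group of order $216$, for $n=3$;
\item the simple group of order $25920$, for $n=4$.
\end{itemize}

\subsection{Finiteness and rigidity}

An irrational coefficient makes $G/\Go$ infinite, already on $\PP^1$. One might hope that this is the only obstruction to the finiteness theorem of \cite{GGK19}. Proposition~\ref{prop:C} shows that it is not. The precise statement is the following.

\begin{bigcor}[Finiteness criterion]\label{cor:D}
For a Calabi--Yau pair $(X,\Delta)$, the group $G/\Go$ is finite if and only if $\Delta$ is a $\Q$-divisor and the cover of Theorem~\ref{thm:B} has no factor of type (5).
\end{bigcor}

In the remaining rational case, the holonomy representation is rigid, and finiteness is replaced by algebraicity.

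\begin{bigthm}[Algebraic holonomy]\label{thm:E}
For a factor of type (5) with rational coefficients, there is an orthonormal basis in which all elements of $G$ have their entries in one number field.
\end{bigthm}

\subsection{Earlier work}

For log smooth pairs and trivial $W$, parallelism of orbifold tensors is due to Campana, Guenancia and P\u aun \cite{CGP13,GP16}. Our proof of Theorem~\ref{thm:A} combines their method with the regularised logarithm used in \cite{CP16}; see \cite{CGGN22} for the case $\Delta=0$.

The splitting argument for the rationally connected factor follows the plan of Druel, Guenancia and P\u aun for Fano varieties \cite{DGP24}, and uses their splitting theorem. We take Theorem~\ref{thm:MW} as given. For non-projective $X$ with $\Delta\neq0$, Theorem~\ref{thm:B} therefore depends on the preprint \cite{MWWZ}.

Dailly has studied stability for log Fano pairs with standard coefficients \cite{Dai26a}, and holonomy for varieties with semipositive anticanonical bundle \cite{Dai26b}. Guenancia treats reduced boundaries in \cite{Gue26}. Virtual abelianity of $\pi_1(X_{\mathrm{reg}})$ and of orbifold fundamental groups was proved recently \cite{FGSW26,BF26}. We do not use these results. They do not control $G/\Go$, which is a quotient of the much larger group $\pi_1(\Xo)$.

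The flat metrics in our examples are not new. They are the parabolic Lauricella metrics of \cite{DM86,CHL05,Pan09,dBP25}.

\subsection{Outline of the paper}

Part~\ref{part:I} compares $\omega_\alpha$ with a model metric, and Part~\ref{part:II} deduces Theorem~\ref{thm:A}. Part~\ref{part:III} starts from the observation that each $D_i$ contributes a complex reflection to $G$. Non-standard coefficients give reflections of order at least three, and these survive on all orbi-\'etale covers. This leads to Theorem~\ref{thm:B}. The last two sections contain the consequences and the examples.

\part{Preparations}\label{part:I}

\section{Notation and conventions}

\subsection{Pairs and resolutions}

Let $(X,\Delta)$ be a Calabi--Yau pair of dimension $n$. The conditions that $K_X+\Delta$ be $\R$-Cartier with $c_1=0$ are rational and linear in the $d_i$. Hence some $\Q$-divisor with the same support also defines a Calabi--Yau pair, which allows us to quote results stated for $\Q$-divisors. The singularities of $X$ are rational. In particular, $X$ is projective if it is rationally connected \cite{Nam02}.

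Let $U\subset X$ be the open set where $X$ and $\supp\Delta$ are smooth. Its complement has codimension at least two. Fix a log resolution $\pi\colon\tX\to X$ that is a composition of blow-ups and an isomorphism over $U$. We require that $\pi^{-1}(X\setminus U)$ is a divisor $E=\sum E_j$ and that the strict transforms of the $D_i$ are disjoint. We denote these again by $D_i$, and put $D=\sum D_i$. Then $\Xo=\tX\setminus(D\cup E)$ and
$$K_{\tX}+\sum d_iD_i+\sum a_jE_j\equiv0,\qquad a_j<1.$$
Let $s_i$ and $t_j$ be the canonical sections of $\mathcal O(D_i)$ and $\mathcal O(E_j)$. We measure them with smooth metrics for which their norms are at most one. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and $\Theta(L)\in c_1(L)$ for curvature forms.

\subsection{Covers}

Let $\gamma\colon Y\to X$ be finite and surjective, with $Y$ normal and connected. Define $\Delta_Y$ by $K_Y+\Delta_Y=\gamma^*(K_X+\Delta)$. A prime divisor with ramification index $e$ over a divisor with coefficient $d$ receives the coefficient $d'$ given by $1-d'=e(1-d)$.

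We call $\gamma$ a \emph{crepant cover} if $\Delta_Y\ge0$. It is then \'etale over $\Xo$ by purity. Moreover, $(Y,\Delta_Y)$ is a Calabi--Yau pair \cite[Prop.~5.20]{KM98}, and K\"ahler classes pull back to K\"ahler classes \cite{Var89}. Orbi-\'etale covers are crepant, and they are closed under composition and products. By the theorem of Grauert--Remmert, every finite connected \'etale cover of $\Xo$ extends to a normal finite cover of $X$.

\subsection{Holonomy}

Fix $x\in\Xo$ and put $V=T_x\Xo$, so that $G\subset\U(V)$. The following facts hold on any Ricci-flat K\"ahler manifold, complete or not; see \cite[\S\S2, 4, 5]{GGK19}.
\begin{itemize}
\item The group $\Go$ is a product of groups $\SU(k)$ and $\Sp(k)$, acting in the standard way on mutually orthogonal subspaces. It is thus compact, connected and semisimple.
\item The group $\Go$ does not change if the manifold is replaced by a connected open subset.
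\item Parallel transport induces a surjection $\pi_1(\Xo)\to G/\Go$.
\end{itemize}
A \emph{meridian} of $D_i$ is a loop that runs from $x$ to a small disc transversal to $D_i\cap U$, turns once around the centre in the positive direction, and returns along the same path. The meridians of $D_i$ form a conjugacy class in $\pi_1(\Xo)$.

\section{Singular Ricci-flat metrics}

\subsection{Existence}

Let $\theta$ be the pull-back to $\tX$ of a K\"ahler form in $\alpha$. By the $\partial\bar\partial$-lemma, there is a smooth volume form $dV$ on $\tX$ such that
$$\mu_X:=\frac{dV}{\prod|s_i|^{2d_i}\prod|t_j|^{2a_j}}$$
has vanishing Ricci form on $\Xo$. Its density lies in $L^p$ for some $p>1$.

\begin{thm}[{Existence, \cite{EGZ09}, \cite[App.~B]{BBEGZ19}}]
There is a unique positive current $\omega=\omega_\alpha=\theta+dd^c\varphi$, with $\varphi$ bounded, such that $\omega^n$ is a constant multiple of $\mu_X$. It is a smooth Ricci-flat K\"ahler metric on $\Xo$. \qed
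\end{thm}

\begin{lem}[Covers and products]\label{lem:cover}
\leavevmode
\begin{enumerate}
\item If $\gamma\colon Y\to X$ is a crepant cover, then $\gamma^*\omega_\alpha=\omega_{\gamma^*\alpha}$. The holonomy group $G_Y$ is the union of those cosets of $\Go$ in $G$ that come from $\pi_1(\gamma^{-1}(\Xo))$.
\item On a product of Calabi--Yau pairs, all but at most one of which have $b_1=0$, every singular Ricci-flat metric is a product of such metrics.
\end{enumerate}
\end{lem}

\begin{proof}
Up to a constant, $\mu_X$ is determined by two properties: it does not charge proper analytic subsets, and its Ricci current equals $[\Delta]$ outside codimension two. These properties are compatible with crepant covers and with products. In (2), the K\"ahler class is a sum of K\"ahler classes from the factors by the K\"unneth formula. Both statements about metrics now follow from uniqueness.

The Zariski-open subset $\gamma^{-1}(\Xo)\subset Y^\circ$ has the same restricted holonomy as $Y^\circ$, and its fundamental group surjects onto $\pi_1(Y^\circ)$. This gives the description of $G_Y$.
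\end{proof}

\subsection{Comparison with a model metric}

There are numbers $c_j>0$ such that $-\sum c_jE_j$ is $\pi$-ample. For small $c_j$ and suitable metrics, the function
$$\psi:=-1+\sum c_j\log|t_j|^2$$
has the property that $\omega_0:=\theta+dd^c\psi$ extends from $\tX\setminus E$ to a K\"ahler form on $\tX$.

Put $\eta=\kappa\sum|s_i|^{2(1-d_i)}$ and $\omega_c=\omega_0+dd^c\eta$. For small $\kappa>0$ we have $\omega_c\ge\omega_0/2$, and $\omega_c$ is comparable to \eqref{eq:model} near every point of $D$.

Comparability of $\omega$ with $\omega_c$ on compact subsets of $U$ goes back to \cite{GP16}. We also need a bound near $E$. Its proof uses the Chern--Lu inequality as in \cite{JMR16}, together with the auxiliary functions of \cite{Pau08}.

\begin{prop}[Polynomial bounds]\label{prop:estimate}
There are constants $C,M>0$ such that
$$C^{-1}e^{M\psi}\,\omega_c\le\omega\le Ce^{-M\psi}\,\omega_c\qquad\text{on }\Xo.$$
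\end{prop}

\begin{proof}
The quotient $\omega^n/\omega_c^n$ is comparable to $\prod|t_j|^{-2a_j}$, so it suffices to prove the first inequality.

\emph{Step 1. Approximation.} For $0<\varepsilon\le1$, let $\omega_\varepsilon=\theta+\varepsilon\omega_0+dd^c\varphi_\varepsilon$ be the solution of
$$\omega_\varepsilon^n=\frac{c_\varepsilon\,dV}{\prod|s_i|^{2d_i}\prod(|t_j|^2+\varepsilon)^{a_j}},\qquad\sup\varphi_\varepsilon=0.$$
By \cite[Thm.~A]{GP16}, it is smooth off $D$ and comparable to $\omega_c$, with constants depending on $\varepsilon$. The densities converge in $L^p$ for some $p>1$. Hence the $\varphi_\varepsilon$ are uniformly bounded and $\omega_\varepsilon\to\omega$ weakly \cite{BEGZ10,DP10}. From now on, constants do not depend on $\varepsilon$.

The functions $\tau_j=\log(|t_j|^2+\varepsilon)$ satisfy $dd^c\tau_j\ge-C\omega_0$. Off $D$ we have
$$\Ric\omega_\varepsilon=\sum a_j\bigl(\Theta(E_j)+dd^c\tau_j\bigr).$$
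With $\tau=\sum_{a_j<0}|a_j|\tau_j$, it follows that $\Ric\omega_\varepsilon\ge-S$, where $S=C\omega_0+dd^c\tau\ge0$.

\emph{Step 2. Local inequalities.} Cover $\tX$ by finitely many small coordinate balls $B_\nu$. On $B_\nu$, let $\omega_\nu$ be the metric \eqref{eq:model}, or the Euclidean metric if $B_\nu$ does not meet $D$. It is flat off $D$ and comparable to $\omega_c$. For $w_\nu=\log\tr_{\omega_\varepsilon}\omega_\nu$, the Chern--Lu inequality gives $\tr_{\omega_\varepsilon}dd^cw_\nu\ge-\tr_{\omega_\varepsilon}S$. Therefore
$$\tr_{\omega_\varepsilon}dd^c(w_\nu+\tau)\ge-C\tr_{\omega_\varepsilon}\omega_0.$$
The differences $w_\nu-\log\tr_{\omega_\varepsilon}\omega_c$ are uniformly bounded. We can thus choose smooth functions $\rho_\nu$ on $\overline B_\nu$, independent of $\varepsilon$, that vanish on smaller balls covering $\tX$ and are so negative near $\partial B_\nu$ that $w=\max_\nu(w_\nu+\rho_\nu)$ is continuous on $\tX\setminus D$.

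\emph{Step 3. Maximum principle.} For $0<\delta\le1$, consider
$$F=w+\tau+A(\psi+\eta-\varphi_\varepsilon)+\delta\sum\log|s_i|^2.$$
It tends to $-\infty$ along $D\cup E$, so it attains its maximum at a point of $\Xo$. There we may replace $w$ by a function $w_\nu+\rho_\nu$ that realises it. Since $dd^c(\psi+\eta-\varphi_\varepsilon)\ge\omega_c-\omega_\varepsilon$, we find at this point
$$0\ge(A-C')\tr_{\omega_\varepsilon}\omega_c-An,$$
with $C'$ independent of $A$ and $\delta$. Taking $A=C'+1$ gives $F\le C$ at the maximum, hence everywhere. As $\delta\to0$, we obtain
$$\log\tr_{\omega_\varepsilon}\omega_c\le C-\tau-A\psi\le C-M\psi.$$
Now let $\varepsilon\to0$.
\end{proof}

\part{The Bochner principle for pairs}\label{part:II}

\section{Proof of Theorem~\ref{thm:A}}

\subsection{Integration by parts}

The current $\omega^{n-1}$ on $\tX$ is closed, positive and cohomologous to $\theta^{n-1}$. It does not charge $D\cup E$. Since $E_j$ is exceptional, $E_j\cdot\theta^{n-1}=0$.

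\begin{lem}[Functions of logarithmic growth]\label{lem:stokes}
Let $u$ be a smooth function on $\Xo$ with $|u|\le-C\psi$. If the negative part of $dd^cu\wedge\omega^{n-1}$ is integrable, then $\int_{\Xo}dd^cu\wedge\omega^{n-1}\le0$.
\end{lem}

\begin{proof}
Let $\chi\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Put
$$\chi_k=\chi(\psi/k),\qquad\xi_l=\chi\Bigl(l^{-1}\sum\log|s_i|^2\Bigr).$$
The product $\chi_k\xi_l$ has compact support in $\Xo$, so
$$\int\chi_k\xi_l\,dd^cu\wedge\omega^{n-1}=\int u\,dd^c(\chi_k\xi_l)\wedge\omega^{n-1}.$$
On the support of $\chi_k$, the function $u$ is bounded and $\omega$ is comparable to $\omega_c$. A computation with \eqref{eq:model} gives
$$\int\bigl(|dd^c\xi_l|_{\omega_c}+|d\xi_l|^2_{\omega_c}\bigr)\,\omega_c^n=O(1/l).$$
As $l\to\infty$, the right-hand side of the identity thus tends to $I_k=\int u\,dd^c\chi_k\wedge\omega^{n-1}$. By Fatou's lemma, it remains to show that $I_k\to0$.

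We have $dd^c\psi=\omega_0-\theta$, and $|u|\le2Ck$ on the support of $dd^c\chi_k$. Hence
$$|I_k|\le C'\int_{\{-2k\le\psi\le-k\}}\bigl(\omega_0+k^{-1}d\psi\wedge d^c\psi\bigr)\wedge\omega^{n-1}.$$
The term with $\omega_0$ tends to zero, because $\omega_0\wedge\omega^{n-1}$ has finite mass.

For the other term, choose a smooth convex function $f$ that is constant near $-\infty$, with $f''>0$ on $[-2,-1]$ and $f'=1$ on $[-\frac12,\infty)$. Then $kf(\psi/k)$ is smooth on $\tX$. Stokes' theorem gives
$$\frac1k\int f''(\psi/k)\,d\psi\wedge d^c\psi\wedge\omega^{n-1}=\int f'(\psi/k)\,(\theta-\omega_0)\wedge\omega^{n-1}.$$
The right-hand side converges to $\sum c_jE_j\cdot\theta^{n-1}=0$.
\end{proof}

\subsection{Twisted tensors}

We prove a slightly stronger statement, which will also yield a slope inequality in Section~\ref{sec:covering}.

\begin{prop}[Bochner principle with a twist]\label{prop:bochner}
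Let $L$ be a line bundle on $\tX$ with a smooth metric, and let $\sigma\ne0$ be an orbifold tensor with values in $W\otimes L^{-1}$. Then $|\sigma|\le Ce^{-M\psi}$ for some $C$ and $M$, and
$$L\cdot\theta^{n-1}\le0.$$
If equality holds, the line spanned by $\sigma$ is parallel off the zero set of $\sigma$. If $L$ is the trivial Hermitian bundle, then $\sigma$ is parallel.
\end{prop}

\begin{proof}
\emph{Step 1. Growth.} Let $\mathcal E$ be the sheaf on $\tX$ of holomorphic tensors on $\Xo$, of the same type and with the same values as $\sigma$, that are locally bounded for $\omega_c$. Near a point of $D\cup E$, the local system $W$ is an orthogonal sum of systems of rank one. With the model metric, the twisted tensor bundle is then an orthogonal sum of line bundles with frames of norm $\prod|z_k|^{b_k}$, for real numbers $b_k$. Thus $\mathcal E$ is locally free.

By assumption, $\sigma$ is a section of $\mathcal E$ over $U$, hence a section of $(\pi_*\mathcal E)^{**}$ over $X$. The coherent sheaf $(\pi_*\mathcal E)^{**}/\pi_*\mathcal E$ is annihilated by a power of the ideal of $X\setminus U$. So $\sigma$ has poles of finite order along $E$. Proposition~\ref{prop:estimate} gives the bound for $|\sigma|$.

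\emph{Step 2. The Bochner formula.} The tensor bundles of $(\Xo,\omega)$ have zero mean curvature, and $W$ is flat. For $\delta>0$ and $u_\delta=\log(|\sigma|^2+\delta)$, we therefore have
$$\tr_\omega dd^cu_\delta=\frac{|\sigma|^2}{|\sigma|^2+\delta}\tr_\omega\Theta(L)+c\,\frac{\delta|\nabla\sigma|^2+|\sigma\wedge\nabla\sigma|^2}{(|\sigma|^2+\delta)^2}.$$
Here $c>0$ is a normalising constant and $|\sigma\wedge\nabla\sigma|^2=|\sigma|^2|\nabla\sigma|^2-|\langle\nabla\sigma,\sigma\rangle|^2$. The first term is integrable, and Step~1 shows that Lemma~\ref{lem:stokes} applies to $u_\delta$. So the integral of the right-hand side against $\omega^n$ is at most zero.

If $\Theta(L)=0$, this gives $\nabla\sigma=0$. In general, let $\delta\to0$ to find
$$n\,L\cdot\theta^{n-1}+c\int\frac{|\sigma\wedge\nabla\sigma|^2}{|\sigma|^4}\,\omega^n\le0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
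Orbifold tensors are parallel by Proposition~\ref{prop:bochner}. Conversely, a parallel tensor has constant norm, so it is an orbifold tensor by Proposition~\ref{prop:estimate}.
\end{proof}

We will use that a compact subgroup of $\mathrm{GL}(V)$ and its complexification have the same invariant tensors, and that the complexification is the full stabiliser of these tensors \cite[Prop.~3.1]{Del82}.

\begin{cor}[Change of K\"ahler class]\label{cor:class}
Let $\omega$ and $\omega'$ be singular Ricci-flat metrics on $(X,\Delta)$, with holonomy groups $G$ and $G'$. Then $\det G=\det G'$, and the closures of $G$ and $G'$ are conjugate in $\mathrm{GL}(V)$. If $\omega$ is flat, the two Levi-Civita connections agree.
\end{cor}

\begin{proof}
The volume forms are proportional, which gives the first claim. By Theorem~\ref{thm:A}, the two closures have the same invariant tensors. They are thus maximal compact subgroups of the same reductive group, and hence conjugate.

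If $\omega$ is flat, it turns $T\Xo$ into a unitary local system $W$. The identity $T\Xo\to W$ is an orbifold tensor by Proposition~\ref{prop:estimate}. It is therefore parallel for $\omega'$.
\end{proof}

\part{Holonomy}\label{part:III}

\section{Complex reflections}

\subsection{Holonomy around the boundary}

A \emph{reflection with eigenvalue $\lambda\ne1$} is a linear map conjugate to $\operatorname{diag}(\lambda,1,\dots,1)$. Its $\lambda$-eigenvectors are its \emph{roots}. The proof of the next statement needs no regularity of $\omega$ along $D_i$ beyond Proposition~\ref{prop:estimate}.

\begin{prop}[Meridians give reflections]\label{prop:reflection}
Let $h\in G$ be parallel transport along a meridian of $D_i$. Then the coset $h\Go$ contains a reflection with eigenvalue $e^{2\pi\sqrt{-1}d_i}$.
\end{prop}

\begin{proof}
\emph{Step 1. A limit of frames.} Write $d=d_i$ and $r_0=\operatorname{diag}(e^{2\pi\sqrt{-1}d},1,\dots,1)$. Use the coordinates of \eqref{eq:model}, with the meridian lying in the disc $\{y=0\}$. On the universal cover of the punctured disc, view the frame
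$$e(z)=(z^d\partial_z,\partial_{y_2},\dots,\partial_{y_n})$$
as an isomorphism $\C^n\to T_{(z,0)}X$. It is bounded for $\omega$, and so is its inverse. One turn changes it to $e(z)r_0$.

Let $P_t\colon V\to T_{(t,0)}X$ be parallel transport along the tail of the meridian, followed by the positive real axis. Along some sequence $t\to0$, the maps $P_t^{-1}e(t)$ converge to an isomorphism $Q\colon\C^n\to V$. Put $r=Qr_0Q^{-1}$.

\emph{Step 2. The action on invariants.} The element $h$ acts unitarily on the $\Go$-invariant tensors of each type. Let $v$ be such a tensor with $hv=\lambda v$. It extends to a parallel tensor $\sigma$ along the universal cover of the punctured disc, and one turn multiplies $\sigma$ by $\lambda$. The tensor-valued function $f(z)=e(z)^{-1}\sigma(z)$ is holomorphic and bounded, and one turn changes it to $\lambda r_0^{-1}f(z)$.

Consider a component of $f$ on which $\lambda r_0^{-1}$ acts as $e^{2\pi\sqrt{-1}a}$, with $0\le a<1$. It equals $z^a$ times a single-valued function. That function is $O(|z|^{-a})$, so it is holomorphic at the origin. Hence $f(t)$ converges to a tensor $f_0$ with $r_0f_0=\lambda f_0$. Since $P_t^{-1}e(t)f(t)=v$, we get $Qf_0=v$ and $rv=\lambda v=hv$.

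It follows that $h^{-1}r$ fixes all $\Go$-invariant tensors. So it lies in the complexification $H$ of $\Go$.

\emph{Step 3. Unitarity.} Let $b$ be the Hermitian form on $V$. The orbit $H\cdot b\cong H/\Go$ is a complete, simply connected manifold of non-positive curvature. It is preserved by $h$, hence by $r$, which acts on it isometrically. The powers of $r$ are bounded, so Cartan's theorem provides a fixed point $g\cdot b$ with $g\in H$. The reflection $g^{-1}rg$ is unitary and lies in $hH$. Since $H\cap\U(V)=\Go$, it lies in $h\Go$.
\end{proof}

\begin{notation}[The non-standard reflection group]
Let $\mathcal R\subset G$ be the set of all reflections as in Proposition~\ref{prop:reflection}, taken over all meridians of components with non-standard coefficient. Let $N$ be the subgroup generated by $\mathcal R$. It is normal in $G$. Since $\frac12$ is standard, every element of $\mathcal R$ has order at least three, possibly infinite.
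\end{notation}

\begin{lem}[Subgroups and covers]\label{lem:subgroup}
The group $N$ does not change under orbi-\'etale covers. Every normal subgroup $G'\subset G$ of finite index that contains $N$ is the holonomy group of an orbi-\'etale cover.
\end{lem}

\begin{proof}
In an orbi-\'etale cover, all meridians of non-standard components lift to closed loops. These lifts are exactly the meridians of the non-standard components upstairs. Lemma~\ref{lem:cover} then gives the first claim.

The group $\Go$ is divisible, so it lies in $G'$. Consider the Galois cover defined by $\pi_1(\Xo)\to G/G'$. Its ramification index over $D_i$ is the order in $G/G'$ of a reflection from Proposition~\ref{prop:reflection}. This order is one if $d_i$ is non-standard, and it divides $m$ if $d_i=1-1/m$. So the cover is orbi-\'etale, and its holonomy group is $G'$.
\end{proof}

\subsection{Classification}

The following dichotomy is of a classical kind. We include a proof.

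\begin{prop}[Reflections of order at least three]\label{prop:groups}
Let $n\ge2$, and let $N\subset\U(n)$ be an irreducible subgroup generated by reflections of order at least three. Then either the closure of $N$ contains $\SU(n)$, or $N$ is one of the nine finite groups in Theorem~\ref{thm:B}(6).
\end{prop}

\begin{proof}
Let $\mathfrak k$ be the Lie algebra of the closure.

\emph{Case 1. Some generator $r$ does not centralise $\mathfrak k$.} Let $v$ be a root of $r$ and $\lambda$ its eigenvalue. The eigenvalues $\lambda,1,\lambda^{-1}$ of $\operatorname{Ad}r$ are distinct. The eigenspaces for $\lambda^{\pm1}$ are $\Hom(v^\perp,\C v)$ and $\Hom(\C v,v^\perp)$. As $\mathfrak k_\C$ is stable under adjoints, it contains $v\otimes w^*$ and $w\otimes v^*$ for some non-zero $w\perp v$. So $\mathfrak k\supset\su(\C v+\C w)$.

Let $P$ be a maximal subspace of dimension at least two with $\su(P)\subset\mathfrak k$. Suppose that a generator $s$ does not preserve $P$. Then $P'=P+sP$ has dimension $\dim P+1$, and $P\cap sP$ is a non-zero proper subspace of $sP$. So $\su(sP)\subset\mathfrak k\cap\su(P')$ does not preserve $P$.

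As a real $\su(P)$-module, $\su(P')$ is the sum of the stabiliser of $P$ and an irreducible module isomorphic to $P$, which does not occur in the stabiliser. Hence $\mathfrak k$ contains this second summand, which generates $\su(P')$. This contradicts maximality. Thus $P$ is $N$-invariant, and $P=\C^n$.

\emph{Case 2. All generators centralise $\mathfrak k$.} By Schur's lemma, $\mathfrak k$ consists of scalars, so $N$ has finite image in $\PU(n)$. A reflection has the same order as its image in $\PU(n)$. Hence $\det N$ is finite, and so is $N$.

We now inspect the classification of finite irreducible reflection groups \cite{ST54,LT09}. The symmetric groups contain no reflections of order at least three, and in the groups $G(m,p,n)$ all such reflections are diagonal. Among the exceptional groups, exactly the nine listed ones are generated by such reflections.
\end{proof}

\section{Covering constructions}\label{sec:covering}

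\subsection{Splitting the rationally connected factor}

We quote three results on a normal projective variety $X$ with an ample divisor $H$.

\begin{thm}[Algebraic ingredients]\label{thm:quoted}
\leavevmode
\begin{enumerate}
\item If all non-zero torsion-free quotients of a foliation $\mathcal F\subset\mathcal T_X$ have positive $H$-degree, then the leaves of $\mathcal F$ are algebraic \cite{BM16,KST07}.
\item Assume that $(X,\Delta)$ is klt for some effective $\Q$-divisor $\Delta$, and that $\mathcal T_X=\mathcal F_1\oplus\mathcal F_2$ is a sum of foliations with algebraic leaves. Then a quasi-\'etale cover of $X$ is a product $Y_1\times Y_2$ of normal projective varieties, and the decomposition lifts to the canonical one \cite[\S4]{DGP24}.
\item If $(X,\Delta)$ is klt and $X$ is rationally connected, then $X$ has no non-zero reflexive forms of positive degree \cite[Thm.~5.1]{GKKP11}. \qed
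\end{enumerate}
\end{thm}

If $X$ is rationally connected, then $H_1(U,\Z)$ is finite. Indeed, $H^1(\tX,\R)=0$, and the classes of the $E_j$ are linearly independent by the negativity lemma. The Gysin sequence then gives $H^1(U,\R)=0$.

\begin{prop}[De Rham splitting]\label{prop:split}
Let $(X,\Delta)$ be a Calabi--Yau pair all of whose quasi-\'etale covers are rationally connected. If $G$ acts reducibly on $V$, then some quasi-\'etale cover of $(X,\Delta)$ is a product of two Calabi--Yau pairs of positive dimension.
\end{prop}

\begin{proof}
The variety $X$ is projective. Fix an ample divisor $H$.

\emph{Step 1. Quotients of $\mathcal T_X$ have positive degree.} In this step, we use the Ricci-flat metric in $c_1(H)$. Suppose that $\mathcal Q$ is a torsion-free quotient of rank $p>0$ and non-positive degree. Let $L\subset\Omega^p_{\tX}$ be the saturated line bundle that agrees generically with $\det\mathcal Q^*$. Then $L\cdot\theta^{n-1}\ge0$.

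The inclusion is an orbifold tensor $\sigma$ with values in $L^{-1}$, and its zero set has codimension at least two. By Proposition~\ref{prop:bochner}, we have $L\cdot\theta^{n-1}=0$, and $L$ is parallel off this zero set. The induced connection on $L$ is flat, because $\Go$ is semisimple. Thus $u=\log|\sigma|^2$ satisfies $dd^cu=\Theta(L)$ there.

Since $u\le-C\psi$, the function $u+C\psi$ extends to a quasi-plurisubharmonic function on $\tX$. The support theorem for closed currents gives
$$dd^cu=\Theta(L)+\sum b_i[D_i]+\sum e_j[E_j],\qquad b_i\ge0.$$
Intersecting with $\theta^{n-1}$ shows that all $b_i$ vanish. Hence $L|_U$ is unitary flat. As $H_1(U,\Z)$ is finite, $L|_U$ becomes trivial on a finite \'etale cover of $U$. The corresponding quasi-\'etale cover of $X$ then carries a non-zero reflexive $p$-form. This contradicts Theorem~\ref{thm:quoted}(3).

\emph{Step 2. The splitting extends across the boundary.} Let $\Pi$ be the parallel orthogonal projection onto a proper non-zero parallel subbundle of $T\Xo$. It is an orbifold tensor. In the coordinates of \eqref{eq:model}, its coefficients satisfy the following bounds:
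\begin{itemize}
\item those of $dz\otimes\partial_{y_k}$ are $O(|z|^{-d_i})$;
\item those of $dy_k\otimes\partial_z$ are $O(|z|^{d_i})$;
\item all others are bounded.
\end{itemize}
Since $0<d_i<1$, the map $\Pi$ extends holomorphically to $U$ and preserves the tangent bundle of $D_i\cap U$.

By reflexivity, we obtain a decomposition $\mathcal T_X=\mathcal F_1\oplus\mathcal F_2$. The summands are involutive, because they are parallel on $\Xo$. A $\Pi$-invariant hyperplane contains the image or the kernel of $\Pi$. So each $D_i$ is invariant under $\mathcal F_1$ or under $\mathcal F_2$.

\emph{Step 3. End of the proof.} Quotients of $\mathcal F_k$ are quotients of $\mathcal T_X$. By Step~1 and Theorem~\ref{thm:quoted}(1), both foliations have algebraic leaves. Theorem~\ref{thm:quoted}(2) provides a quasi-\'etale cover $Y_1\times Y_2$. By Step~2, each boundary component is pulled back from one of the factors. Restricting to general fibres of the two projections shows that both factors are Calabi--Yau pairs.
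\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

It suffices to find an orbi-\'etale cover that is a product of pairs of types (1)--(6), each of which has its type for every one of its K\"ahler classes. Indeed, we can merge the tori into one. The other factors have $b_1=0$, so Lemma~\ref{lem:cover} splits the metric. We argue by induction on $n$.

\subsubsection*{Step 1. Reductions}

Suppose that some orbi-\'etale cover has no boundary. Theorem~\ref{thm:MW}, which is \cite[Thm.~A]{BGL22} in this case, decomposes a further cover into factors of types (1)--(3). Their holonomy is as stated. Indeed, it becomes connected on a quasi-\'etale cover \cite[Thm.~C]{CGGN22}. Counting reflexive forms with Theorem~\ref{thm:A} then identifies $\Go$, and $G=\Go$ because $G$ fixes the volume form or the symplectic form; compare \cite[Prop.~F]{GGK19}.

If some orbi-\'etale cover is a product of two Calabi--Yau pairs of positive dimension, we conclude by induction.

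We may therefore assume that every orbi-\'etale cover $Y$ has non-zero boundary and is not such a product. By Theorem~\ref{thm:MW}, every such $Y$ is rationally connected. Fix a K\"ahler class on $X$. By Proposition~\ref{prop:split}, every $G_Y$ acts irreducibly on $V$.

\subsubsection*{Step 2. The determinant}

The character $\det\colon G\to\U(1)$ is trivial on $\Go$, so its image is a quotient of $H_1(\Xo,\Z)$. The quotient of this homology group by the meridians is the finite group $H_1(U,\Z)$. By Proposition~\ref{prop:reflection}, meridians of standard components have determinants of finite order. Thus $\det N$ has finite index in $\det G$.

By Lemma~\ref{lem:subgroup}, we may replace $X$ by the cover with holonomy group $\{g\in G\mid\det g\in\det N\}$. As $\det N\subset\Gamma\subset\det G$, we then have
$$\det G=\det N=\Gamma.$$
The boundary is non-zero, so $\Gamma\ne\{1\}$ and $N\ne\{1\}$. In particular, some coefficient is non-standard.

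\subsubsection*{Step 3. The group $N$ is irreducible}

The fixed space of $N$ is a proper $G$-invariant subspace, so it is zero. Decompose $V=\bigoplus V_k$ into irreducible $N$-modules. Every reflection in $\mathcal R$ acts non-trivially on exactly one summand, and every summand is moved by some reflection. The $V_k$ are therefore pairwise non-isomorphic, and $G$ permutes them.

The kernel of this permutation action contains $N$. By Lemma~\ref{lem:subgroup}, it is the holonomy group of an orbi-\'etale cover, and hence irreducible. So there is only one summand. As $N$ lies in the holonomy group of every orbi-\'etale cover, this also proves the last assertion of the theorem.

\subsubsection*{Step 4. Identification of the group}

If $n=1$, then $G=\Gamma$ and the pair is of type (4). If $n\ge2$, we apply Proposition~\ref{prop:groups}.

Suppose that the closure of $N$ contains $\SU(n)$. Then $\Go$ is a closed, connected, normal subgroup of $\SU(n)$, so it is $\SU(n)$ or trivial. In the first case, $G=\U_\Gamma(n)$. In the second case, the metric is flat and $G$ is a quotient of the finitely generated group $\pi_1(\Xo)$. It is dense in $\U_\Gamma(n)$ by Step~2. These are types (4) and (5).

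Suppose that $N$ is finite. Its centraliser in $G$ has finite index, and consists of scalars whose determinants lie in $\det N$. So $G$ is finite, and the metric is flat. By Lemma~\ref{lem:subgroup}, an orbi-\'etale cover has holonomy group $N$. It is of type (6).

\subsubsection*{Step 5. Other K\"ahler classes}

By Corollary~\ref{cor:class}, flatness and $\det G$ do not depend on the class, and neither does the closure of $G$, up to conjugation. In the flat case, $G$ itself is independent of the class. In the non-flat case, the argument of Step~4 gives $G=\U_\Gamma(n)$ for every class. Irreducibility on covers is independent of the class for the same reason. \qed

\section{Finiteness and rigidity}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Finiteness of $G/\Go$ and rationality of the coefficients are both invariant under orbi-\'etale covers, and can be checked on the factors of a product. For types (1)--(3) and (6), the group $G/\Go$ is finite and the coefficients are rational. For type (4), we have $G/\Go\cong\Gamma$, which is finite exactly when the coefficients are rational. For type (5), the group $G/\Go=G$ is infinite.
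\end{proof}

Theorem~\ref{thm:B} also gives the counterpart for pairs of \cite[Thm.~H]{GGK19}.

\begin{cor}[Symmetric differentials]
A Calabi--Yau pair carries a non-zero orbifold symmetric differential of positive degree if and only if its holonomy cover has one of the following factors: a torus, a projective line with rational coefficients, or a pair of type (6).
\end{cor}

\begin{proof}
By Theorem~\ref{thm:A}, such differentials correspond to non-constant homogeneous $G$-invariant polynomials on $V$. Taking norms shows that their existence is unchanged on passing to a subgroup of finite index. The listed factors are those with finite holonomy, and these have non-constant invariants. For any other factor, the closure of the holonomy group is transitive on the unit sphere, so all invariant polynomials are constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Let $(X,\Delta)$ be of type (5) with rational coefficients. We write $V$ also for the holonomy local system, and $\rho$ for its monodromy representation.

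\emph{Step 1. An index.} The monodromy around each $D_i$ has finite order. By Kashiwara's theorem \cite{Kas81}, a local system on $\Xo$ that is quasi-unipotent along the $D_i$ is also quasi-unipotent along the $E_j$. As $\rho$ is unitary, it factors through the finitely presented group $\Lambda$ obtained from $\pi_1(\Xo)$ by killing the $m$-th powers of the meridians of $D+E$, for some $m$.

Kawamata's covering lemma \cite[Thm.~1-1-1]{KMM87} gives a Galois cover $Y\to\tX$ with group $K$, where $Y$ is smooth and projective and the ramification indices over $D+E$ are divisible by $m$. Every $W\in\Hom(\Lambda,\U(n))$ then defines a $K$-equivariant unitary local system on $Y$. Set
$$\chi(W)=\sum\nolimits_p(-1)^p\dim H^0(Y,\Omega^p_Y\otimes W)^K.$$
By Hodge symmetry, this is the $K$-invariant part of the index of the Dolbeault complex of $\overline W$. It is therefore locally constant in $W$.

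\emph{Step 2. Invariant forms are parallel.} Let $W$ be close to $\rho$. The eigenvalues of the meridians are $m$-th roots of unity, so a meridian of $D_i$ still acts as a reflection with eigenvalue $e^{2\pi\sqrt{-1}d_i}$.

A form in $H^0(Y,\Omega^p_Y\otimes W)^K$ descends to a holomorphic form on $\Xo$. Near a general point of $D_i$, express it in a multivalued flat frame that diagonalises the monodromy. The components with trivial monodromy are holomorphic forms. The remaining component is a sum of terms
$$z^{-d_i}f\,dz\wedge dy_I\qquad\text{and}\qquad z^{1-d_i}g\,dy_J,$$
with $f$ and $g$ holomorphic. All of these are bounded for \eqref{eq:model}. By Theorem~\ref{thm:A},
$$H^0(Y,\Omega^p_Y\otimes W)^K\subset\Hom_{\pi_1(\Xo)}\bigl(\textstyle\bigwedge^pV,W\bigr).$$

\emph{Step 3. Rigidity.} The closure of $G$ contains $\SU(n)$, so the $\bigwedge^pV$ are irreducible. For $W=V$, the right-hand side above vanishes unless $p=1$, when it is spanned by the identity of $T\Xo$.

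The pull-back of this $V$-valued one-form is square integrable on $Y$, because the pull-back of $\omega$ has finite mass. So it extends holomorphically, and $\chi(V)=-1$.

For $W$ near $\rho$, we get $\chi(W)=-1$, so $W$ contains some $\bigwedge^pV$. But $W$ is irreducible and its character is close to that of $V$. Hence $W\cong V$.

The conjugacy class of $\rho$ is thus open in $\Hom(\Lambda,\U(n))$. This is a real algebraic set defined over $\Q$, so points with algebraic coordinates are dense in it. One of them is conjugate to $\rho$. Since $\Lambda$ is finitely generated, its entries lie in one number field.
\end{proof}

\section{Examples}

This section proves Proposition~\ref{prop:C}. Let $n\ge2$. A Calabi--Yau pair on $\PP^n$ has irreducible holonomy by Proposition~\ref{prop:split}. If none of its coefficients is standard, it has no non-trivial orbi-\'etale cover, and is therefore itself of type (4), (5) or (6).

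\subsection{Pairs of type (4)}

\begin{example}[Smooth boundary]
Let $D\subset\PP^n$ be a smooth hypersurface of degree $k>2n+2$, and let $\Delta=\frac{n+1}kD$. The coefficient is non-standard. The group $\pi_1(\PP^n\setminus D)$ is cyclic, so a flat metric would have reducible holonomy. The pair is thus of type (4).
\end{example}

\subsection{Lauricella pairs}

Let $\mu_0,\dots,\mu_{n+1}$ be positive numbers with sum one. View $\PP^n$ as the space of non-constant tuples $(x_0,\dots,x_{n+1})\in\C^{n+2}$ modulo affine maps of $\C$, and set
$$\Delta_\mu=\sum\nolimits_{i<j}(\mu_i+\mu_j)\,\{x_i=x_j\}.$$
This divisor has degree $n+1$. Along the subspace where the points indexed by a proper subset $I$ coincide, its multiplicity is $(|I|-1)\sum_{i\in I}\mu_i$. This is less than the codimension $|I|-1$. So $(\PP^n,\Delta_\mu)$ is a Calabi--Yau pair.

\begin{lem}[Holonomy of Lauricella pairs]\label{lem:lauricella}
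The Ricci-flat metric of $(\PP^n,\Delta_\mu)$ is flat. Suppose that all $\mu_i$ lie in $\frac1m\Z$, and that $\sum_i\{k\mu_i\}\in\{1,n+1\}$ for all $k$ prime to $m$, where braces denote the fractional part. Then the holonomy group is finite and defined over $\Q(e^{2\pi\sqrt{-1}/m})$.
\end{lem}

\begin{proof}
We use standard facts from \cite{DM86}. Consider the multivalued form
$$\vartheta=\prod(t-x_i)^{-\mu_i}\,dt,$$
normalised to behave like $dt/t$ at infinity. It is invariant under affine maps. It has values in a local system $\mathbb L$ of rank one on $\PP^1\setminus\{x_i\}$. The spaces $H^1(\PP^1\setminus\{x_i\},\mathbb L)$ form a local system $W$ of rank $n$ on $\Xo$. Its intersection form is definite when the weights add up to $1$ or to $n+1$. In particular, $W$ is unitary.

The class of $\vartheta$ lies in $H^1(\C\setminus\{x_i\},\mathbb L)$, and its residue at infinity is constant. Its derivative is therefore a holomorphic map $\sigma\colon T\Xo\to W$.

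The direction $(c_i)$ is mapped to the class of $\sum c_i\mu_i\,\vartheta/(t-x_i)$. By comparing pole orders, this form is exact only if it equals $d\bigl(f\prod(t-x_i)^{-\mu_i}\bigr)$ with $f$ a polynomial of degree at most one. These cases are the infinitesimal affine maps. So $\sigma$ is an isomorphism.

Near a general point of $\{x_i=x_j\}=\{z=0\}$, the periods of $\vartheta$ have the form $f+z^{1-\mu_i-\mu_j}g$, with $f$ and $g$ holomorphic. Thus $\sigma$ is an orbifold tensor. By Theorem~\ref{thm:A} it is parallel, so the metric is flat with holonomy $W$.

Finally, if all $\mu_i$ lie in $\frac1m\Z$, then $W$ is defined over $\Z[e^{2\pi\sqrt{-1}/m}]$. Its Galois conjugates are the local systems for the weights $\{k\mu_i\}$. If all of these are unitary, the monodromy is discrete and bounded, hence finite.
\end{proof}

\begin{example}[Infinitely many components with rational coefficients]
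Let $m\ge\max(7,n+2)$ be prime, and let $\mu=\frac1m(1,\dots,1,m-n-1)$. The coefficients $2/m$ and $1-n/m$ are non-standard, and the meridians are reflections of order $m$. Reflections in the nine exceptional groups have order at most five. So the pair is of type (5), and $G/\Go$ is infinite.

For $n=2$ and $m=7$, this is the plane with the six lines through pairs of four general points. Three concurrent lines have coefficient $2/7$, and the other three have coefficient $5/7$.
\end{example}

\subsection{Pairs of type (6)}

All weights in the table below satisfy the finiteness condition of Lemma~\ref{lem:lauricella}. The \emph{$k$-th Kummer cover} is the map $\PP^n\to\PP^n$ given by $x_i-x_{n+1}=u_i^k$. In the cases listed it is crepant, and so is the quotient map in the third row. By Lemma~\ref{lem:cover}, all these pairs are flat with finite holonomy.

\begin{center}
\renewcommand{\arraystretch}{1.25}
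\begin{tabular}{llll}
$\mu$ & modification & non-standard coefficients & $N$\\ \hline
$\frac16(1,1,1,3)$ & third Kummer cover & $1/3$ & $G_4$\\
$\frac16(1,1,1,3)$ & second Kummer cover & $1/3$ & $G_5$\\
$\frac1{12}(1,2,2,7)$ & quotient by $x_1\leftrightarrow x_2$ & $1/4$ & $G_8$\\
$\frac1{12}(1,2,2,7)$ & none & $1/4,\ 1/3$ & $G_{10}$\\
$\frac1{10}(1,3,3,3)$ & none & $2/5,\ 3/5$ & $G_{16}$\\
$\frac1{30}(1,9,9,11)$ & none & $1/3,\ 2/5,\ 3/5$ & $G_{18}$\\
$\frac16(1,1,1,1,2)$ & second Kummer cover & $1/3$ & $G_{25}$\\
$\frac16(1,1,1,1,1,1)$ & none & $1/3$ & $G_{32}$
\end{tabular}
\end{center}

It remains to justify the last column. Each pair, or its double cover in the third row, lives on $\PP^n$ and has no coefficient $1/2$. Its holonomy group is irreducible and generated by meridians, so it is one of the primitive groups of Proposition~\ref{prop:groups}.

In every row, $N$ is thus a normal subgroup of a primitive group, and it contains a reflection. By Clifford's theorem, $N$ is irreducible. Lemma~\ref{lem:subgroup} and Theorem~\ref{thm:B} now give an orbi-\'etale cover of type (6) with holonomy group $N$. Except in the first two rows, $N$ is determined by its rank and by the orders of its generating reflections.

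For $\mu=\frac16(1,1,1,3)$, the holonomy group of the Lauricella pair is generated by reflections of order three. It is defined over $\Q(\sqrt{-3})$, so it is not $G_{20}$. It contains two reflections with orthogonal roots, given by disjoint arcs from $x_0$ to $x_1$ and from $x_2$ to $x_3$. So it is not $G_4$, and must be $G_5$.

The group $G_5$ has no non-trivial quotient of order a power of two. It is therefore also the holonomy group of the second Kummer cover, which gives the second row.

In the first row, $N$ is the normal subgroup of $G_5$ generated by the full twists among $x_0,x_1,x_2$. The corresponding half twists act as reflections of order three, so they are the inverses of the full twists. By the braid relation, they are conjugate in $G_5$. A single conjugacy class of reflections in $G_5$ generates a copy of $G_4$. This completes the proof of Proposition~\ref{prop:C}. \qed

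\begin{thebibliography}{BBEGZ19}
\bibitem[BBEGZ19]{BBEGZ19} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties}, J. reine angew. Math. 751 (2019).
\bibitem[BEGZ10]{BEGZ10} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
\bibitem[BF26]{BF26} L. Braun, F. Figueroa, \emph{Fundamental groups and coregularity: klt pairs with trivial and nef log-anticanonical class}, arXiv:2610.21358.
\bibitem[BGL22]{BGL22} B. Bakker, H. Guenancia, C. Lehn, \emph{Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau varieties}, Invent. Math. 228 (2022).
\bibitem[BM16]{BM16} F. Bogomolov, M. McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016.
\bibitem[CGGN22]{CGGN22} B. Claudon, P. Graf, H. Guenancia, P. Naumann, \emph{K\"ahler spaces with zero first Chern class: Bochner principle, Albanese map and fundamental groups}, J. reine angew. Math. 786 (2022).
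\bibitem[CGP13]{CGP13} F. Campana, H. Guenancia, M. P\u aun, \emph{Metrics with cone singularities along normal crossing divisors and holomorphic tensor fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem[CHL05]{CHL05} W. Couwenberg, G. Heckman, E. Looijenga, \emph{Geometric structures on the complement of a projective arrangement}, Publ. Math. IH\'ES 101 (2005).
\bibitem[CP16]{CP16} F. Campana, M. P\u aun, \emph{Positivity properties of the bundle of logarithmic tensors on compact K\"ahler manifolds}, Compos. Math. 152 (2016).
\bibitem[Dai26a]{Dai26a} L. Dailly, \emph{Stability properties of adapted tangent sheaves on K\"ahler--Einstein log Fano pairs}, arXiv:2601.19608.
\bibitem[Dai26b]{Dai26b} L. Dailly, \emph{Klt varieties with semipositive anticanonical bundle: symmetric tensors, holonomy and structure}, arXiv:2610.37002.
\bibitem[dBP25]{dBP25} M. de Borbon, D. Panov, \emph{Polyhedral K\"ahler metrics on $\mathbb{CP}^n$}, arXiv:2510.17447.
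\bibitem[Del82]{Del82} P. Deligne, \emph{Hodge cycles on abelian varieties}, in: Lecture Notes in Math. 900, Springer, 1982.
\bibitem[DGP24]{DGP24} S. Druel, H. Guenancia, M. P\u aun, \emph{A decomposition theorem for $\Q$-Fano K\"ahler--Einstein varieties}, C. R. Math. 362, S1 (2024), 93--118.
\bibitem[DM86]{DM86} P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).
\bibitem[DP10]{DP10} J.-P. Demailly, N. Pali, \emph{Degenerate complex Monge--Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. 21 (2010).
\bibitem[Dru18]{Dru18} S. Druel, \emph{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. 211 (2018).
\bibitem[EGZ09]{EGZ09} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler--Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
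\bibitem[FGSW26]{FGSW26} X. Fu, B. Guo, J. Song, J. Wang, \emph{Fundamental groups of Calabi--Yau spaces}, arXiv:2610.09269.
\bibitem[GGK19]{GGK19} D. Greb, H. Guenancia, S. Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. 23 (2019).
\bibitem[GKKP11]{GKKP11} D. Greb, S. Kebekus, S. Kov\'acs, T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).
\bibitem[GP16]{GP16} H. Guenancia, M. P\u aun, \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. 103 (2016).
\bibitem[Gue26]{Gue26} H. Guenancia, \emph{Irreducible log Calabi--Yau pairs}, arXiv:2612.26317.
\bibitem[HP19]{HP19} A. H\"oring, T. Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).
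\bibitem[JMR16]{JMR16} T. Jeffres, R. Mazzeo, Y. Rubinstein, \emph{K\"ahler--Einstein metrics with edge singularities}, Ann. of Math. 183 (2016).
\bibitem[Kas81]{Kas81} M. Kashiwara, \emph{Quasi-unipotent constructible sheaves}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981).
\bibitem[KM98]{KM98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[KMM87]{KMM87} Y. Kawamata, K. Matsuda, K. Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987).
\bibitem[KST07]{KST07} S. Kebekus, L. Sol\'a Conde, M. Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}, J. Algebraic Geom. 16 (2007).
\bibitem[LT09]{LT09} G. Lehrer, D. Taylor, \emph{Unitary reflection groups}, Cambridge Univ. Press, 2009.
\bibitem[MW]{MW} S. Matsumura, J. Wang, \emph{Structure theorem for projective klt pairs with nef anti-canonical divisor}, arXiv:2105.14308.
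\bibitem[MWWZ]{MWWZ} S. Matsumura, J. Wang, X. Wu, Q. Zhang, \emph{Beauville--Bogomolov--Yau decomposition for K\"ahler generalized pairs}, arXiv:2506.23218.
\bibitem[Nam02]{Nam02} Y. Namikawa, \emph{Projectivity criterion of Moishezon spaces and density of projective symplectic varieties}, Internat. J. Math. 13 (2002).
\bibitem[Pan09]{Pan09} D. Panov, \emph{Polyhedral K\"ahler manifolds}, Geom. Topol. 13 (2009).
\bibitem[P\u au08]{Pau08} M. P\u aun, \emph{Regularity properties of the degenerate Monge--Amp\`ere equations on compact K\"ahler manifolds}, Chinese Ann. Math. Ser. B 29 (2008).
\bibitem[ST54]{ST54} G. C. Shephard, J. A. Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. 6 (1954).
\bibitem[Var89]{Var89} J. Varouchas, \emph{K\"ahler spaces and proper open morphisms}, Math. Ann. 283 (1989).
\end{thebibliography}

\end{document}
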